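\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\usepackage[a4paper,total={170mm,240mm}]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\theoremstyle{remark}
\newtheorem{openprob}{Open Problem}
\theoremstyle{definition}
\newtheorem{dfn}{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\col}{{\rm col}}

\title{Exponential lower bounds for sums of Gaussian states\\ in the Sachdev--Ye--Kitaev model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the approximation of low-energy states of the quartic Sachdev--Ye--Kitaev (SYK) model on $n$ Majorana operators by linear combinations of fermionic Gaussian states. Superpolynomial lower bounds for the number of terms were known only under an assumption that limits cancellation between them. We use a dimension count and a trace--rank inequality, related to the Schur technique for quadrature rules with arbitrary weights, in order to
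(a) prove a lower bound for the Gaussian rank that is stable under operators of low degree, and
(b) show that, with high probability, every state that attains a fixed positive fraction of the SYK ground energy requires $2^{\Omega(n)}$ Gaussian states, whatever the coefficients are.
This is optimal up to the constant in the exponent.
\end{abstract}

{\bf Keywords:} Schur product, Gaussian rank, SYK model, Arbitrary weights, Variational methods, Complexity.

\tableofcontents

\section{Introduction}

\subsection{Overview}

A basic ansatz for interacting fermions is a sum $\psi=\sum_{j=1}^r a_jg_j$ of Gaussian states, for example of Slater determinants. Its energy can be evaluated with a number of arithmetic operations that is polynomial in $r$ and in the size of the system, see \cite{BG}. We ask how large $r$ must be for the SYK model, the standard random model of strongly interacting fermions. For this model, an efficient quantum algorithm reaches a constant fraction of the ground energy, and Hastings and O'Donnell \cite{HO} asked whether an efficient classical certificate can do the same. Sums of Gaussian states are a natural candidate.

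A single Gaussian state does not suffice \cite{HTS,HSHT}. Hastings \cite{H23} extended this to sums, under an assumption on the norm of the sum. His result covers, for instance, $\exp(o(n^{1/4}))$ mutually orthogonal Gaussian states, see \cite[Theorem~31]{Z}. The case of arbitrary sums remained open. Net arguments as in \cite{ACKK} apply only to an ansatz with at most about $n^3$ parameters, and to our knowledge no superpolynomial lower bound on $r$ was known.

Exponential lower bounds for the number of Gaussian states have recently been proved for tensor products of non-Gaussian states \cite{RS,WWLL}. A state-dependent bound is given in \cite[Theorem~7]{MHOA}, where its consequences for states produced by SYK time evolution are discussed. These results concern the approximation of one prescribed state. The variational problem requires a bound for all states of low energy at once.

Arbitrary coefficients cause the same difficulty in numerical integration. There it can be overcome by the Schur technique, see Krieg and Vyb\'iral \cite{KV}, which bounds the entry-wise square of a Gram matrix from below in terms of its diagonal and the number of nodes. We use a dimension count and an elementary special case of this bound to settle the question above. The paper is organized as follows.

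\begin{itemize}
\item Section~\ref{sec:prelim} contains the definitions and Section~\ref{sec:results} the main results.
\item In Section~\ref{sec:tech}, we explain why cancellation matters and introduce the tools.
\item In Section~\ref{sec:general}, we show that a short sum of Gaussian states has almost the largest possible correlations, even after an operator of low degree has been applied to it.
\item In Section~\ref{sec:syk}, we show that no low-energy state of the SYK model has such correlations, and we prove the main results.
\end{itemize}

\subsection{Preliminaries}\label{sec:prelim}

Let $n$ be even and $\HH=\C^{2^{n/2}}$. The Majorana operators $\gamma_1,\dots,\gamma_n$ are self-adjoint operators on $\HH$ with $\gamma_a\gamma_b+\gamma_b\gamma_a=2\delta_{ab}$. For $S\subset\{1,\dots,n\}$, let $\gamma_S$ be the product of the $\gamma_a$, $a\in S$, in increasing order. For disjoint sets, we define a sign by $\gamma_A\gamma_B=\sgn(A,B)\gamma_{A\cup B}$.

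The $\gamma_S$ form a basis of the operators on $\HH$, and they are traceless unless $S=\emptyset$. We may therefore speak of even and odd operators and of the degree of an operator. The space of operators of degree at most $m$ is denoted by $\cA_m$. The parity $\Pi$ is a self-adjoint unitary that anticommutes with every $\gamma_a$. We call its eigenvectors \emph{homogeneous}.

\begin{dfn}\label{dfn:gauss}
A unit vector $g\in\HH$ is a \emph{Gaussian state} if there is a real orthogonal matrix $O$ such that, with $\tilde\gamma_a=\sum_bO_{ab}\gamma_b$, all the operators $\xi_j=(\tilde\gamma_{2j-1}+i\tilde\gamma_{2j})/2$, $j\le n/2$, annihilate $g$. The \emph{Gaussian rank} $\chi(\psi)$ of $\psi\in\HH$ is the least number of Gaussian states whose linear span contains $\psi$.
\end{dfn}

Gaussian states are homogeneous. The vectors $\xi_{j_1}^*\cdots\xi_{j_l}^*g$ with $j_1<\dots<j_l$ are Gaussian states and form an orthonormal basis of $\HH$. Hence $\chi(\psi)\le2^{n/2}$ for all $\psi$.

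The SYK Hamiltonian is
\begin{equation}\label{eq:H}
H=\sum_{|S|=4}J_S\gamma_S=\frac1{24}\sum_{a,b,\mu,\nu}J_{ab\mu\nu}\gamma_a\gamma_b\gamma_\mu\gamma_\nu,
\end{equation}
where the $J_S$ are independent centered real Gaussian variables of variance $n^{-3}$ and $(J_{ab\mu\nu})$ is their antisymmetric extension. In this normalization, the extreme eigenvalues of $H$ are of order $\pm n$ with high probability \cite[Theorems~1.1 and~1.3]{HO}. This fact is needed only to interpret our results.

To see the connection with quadrature, identify $v\in\HH$ with the function $g\mapsto\langle g,v\rangle$ on the set of Gaussian states. Then $\HH$ is a reproducing kernel Hilbert space, and the minimal worst-case error of quadrature rules with $r$ nodes for the functional $\langle h,\cdot\rangle$ is
\[
e_r(h)=\inf\{\|h-\psi\|\colon \chi(\psi)\le r\}.
\]

\textbf{Further notation.} Inner products are linear in the second argument, and $\langle Y\rangle_\phi=\langle\phi,Y\phi\rangle$. Spectral projections are written as $\one_{\{H\ge E\}}$, and $\ad_HY=[H,Y]$. We put $\binom n{\le m}=\sum_{l\le m}\binom nl$. For a finite family of operators, let $\|(Y_a)\|_\col=\|\sum_aY_a^*Y_a\|^{1/2}$. By the Cauchy--Schwarz inequality,
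\begin{equation}\label{eq:CS}
\Big\|\sum_{a=1}^nV_aY_a\Big\|\le\sqrt n\,\|(Y_a)\|_\col\qquad\text{for unitary }V_1,\dots,V_n.
\end{equation}
The letters $c$ and $C$ denote positive absolute constants that may change from line to line. We often use $\binom nj\le(en/j)^j$ and $(y/j)^j\le e^y$, where such powers equal one for $j=0$.

\subsection{Results}\label{sec:results}

Our main result says that a short sum of Gaussian states has exponentially small weight on the states of extensive energy.

\begin{thm}\label{thm:main}
With probability at least $1-C2^{-n}$, the SYK Hamiltonian satisfies $\|H\|\le Cn$ and
\[
\big\|\one_{\{|H|\ge\varepsilon n\}}\psi\big\|^4\,\le\,Cn\,\chi(\psi)\,\exp(-c\,\varepsilon^{100}n)
\]
for all $0<\varepsilon\le1$ and all unit vectors $\psi\in\HH$.
\end{thm}

The Gaussian states and their coefficients are unrestricted and may depend on $H$. We did not optimize the exponent $100$.

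\begin{cor}\label{cor:main}
On the event of Theorem~\ref{thm:main}, every unit vector $\psi$ satisfies
\begin{equation}\label{eq:energy}
|\langle\psi,H\psi\rangle|\,\le\,Cn\left(\frac{\log(n\chi(\psi))}{n}\right)^{1/100}.
\end{equation}
Moreover, $e_r(h)^2\ge1-C\sqrt{nr}\,\exp(-c\,\varepsilon^{100}n)$ for all $0<\varepsilon\le1$, $r\ge1$ and all unit vectors $h$ in the range of $\one_{\{|H|\ge\varepsilon n\}}$.
\end{cor}

Thus, with high probability, the least Gaussian rank that achieves any fixed fraction in $(0,1]$ of the ground energy is $2^{\Theta(n)}$. Compared with \cite{H23}, the assumption on the norm is removed and the range $\exp(o(n^{1/4}))$ is replaced by the optimal range $\exp(o(n))$. By linearity, mixtures of states of Gaussian rank $\exp(o(n))$ also have energy $o(n)$.

\section{Proof techniques for lower bounds}\label{sec:tech}

\subsection{Limits of termwise estimates}

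If we bound the energy of a unit vector $\sum_ja_jg_j$ by estimating the matrix elements $\langle g_j,Hg_k\rangle$ one by one, we lose a factor $(\sum_j|a_j|)^2$. This factor is not bounded in terms of the number of states.

For example, let $4\mid n$ and let $g$ and $\xi_j$ be as in Definition~\ref{dfn:gauss}. The vector
\[
g_z=\prod_{j=1}^{n/4}(1+z\,\xi_{2j-1}^*\xi_{2j}^*)\,g
\]
is a multiple of a Gaussian state, and it is a polynomial of degree $n/4$ in $z$. By interpolation, $n/4+1$ Gaussian states arbitrarily close to $g$ span the leading coefficient $\xi_1^*\cdots\xi_{n/2}^*g$, which is orthogonal to $\cA_mg$ for all $m<n/2$. A sum of Gaussian states therefore need not resemble any of its terms.

\subsection{A trace--rank inequality}

The Schur technique of \cite{KV} rests on the following result of \cite{V20}. If $M$ is a positive semi-definite matrix of size $\rho$, then
\[
M\circ\overline M-\rho^{-1}({\rm diag}\,M)({\rm diag}\,M)^T
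\]
is positive semi-definite. The size may be replaced by the rank \cite{Kh}. We only need to test this on the vector of ones, where it becomes the elementary inequality $(\tr M)^2\le{\rm rank}(M)\sum_{j,k}|M_{jk}|^2$.

\begin{prop}\label{prop:Schur}
Let $(x_T)$ and $(y_T)$ be finite families in $\HH$, and let the $x_T$ span a space of dimension at most $\rho$. Then
\[
\Big|\sum_T\langle x_T,y_T\rangle\Big|^4\le\rho\,\Big(\sum_T\|x_T\|^2\Big)^2\sum_{T,T'}|\langle y_T,y_{T'}\rangle|^2.
\]
\end{prop}

\begin{proof}
Let $P$ be the orthogonal projection onto the span of the $x_T$, and let $M$ be the Gram matrix of the $Py_T$. The left-hand side is at most $(\sum_T\|x_T\|^2)^2(\tr M)^2$, and $M$ has rank at most $\rho$. Finally, $M$ lies between zero and the Gram matrix of the $y_T$, so it has the smaller Frobenius norm.
\end{proof}

The second ingredient is a dimension count, which also underlies \cite{RS,WWLL}. It is the only way in which the Gaussian rank enters our estimates.

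\begin{lem}\label{lem:dim}
For all $\psi\in\HH$ and $l\le n/6$, we have $\dim\cA_l\psi\le\chi(\psi)\,2^{1-l}\binom nl$.
\end{lem}

\begin{proof}
Let $g$ be Gaussian. Moving the $\xi_j$ to the right shows that $\cA_lg$ is spanned by products of at most $l$ operators $\xi_j^*$ applied to $g$. So $\dim\cA_lg\le\binom{n/2}{\le l}\le2\binom{n/2}l\le2^{1-l}\binom nl$. If $\psi=\sum_ja_jg_j$, then $\cA_l\psi\subset\sum_j\cA_lg_j$.
\end{proof}

We will apply Proposition~\ref{prop:Schur} with $y_T=\gamma_T\phi$ for a homogeneous unit vector $\phi$. For $p>0$, put
\[
W_q(\phi)=\sum_{|S|=q}|\langle\gamma_S\rangle_\phi|^2,\qquad Z_p(\phi)=\sum_{q=0}^np^qW_q(\phi).
\]
Note that $W_0=1$ and that $W_q=0$ for odd $q$. Sorting the pairs $(T,T')$ by their symmetric difference $S$ gives
\begin{equation}\label{eq:gram}
\sum_{T,T'}p^{|T|+|T'|}|\langle\gamma_T\phi,\gamma_{T'}\phi\rangle|^2
=\sum_S(2p)^{|S|}(1+p^2)^{n-|S|}|\langle\gamma_S\rangle_\phi|^2\le e^{p^2n}Z_{2p}(\phi).
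\end{equation}

\subsection{Rotations between copies}\label{sec:copies}

On $\HH^{\otimes(t+1)}$, with factors numbered $0,\dots,t$, the operators
\[
\gamma_a^s=\Pi^{\otimes s}\otimes\gamma_a\otimes I^{\otimes(t-s)},\qquad 1\le a\le n,\quad 0\le s\le t,
\]
are again Majorana operators. Operators on $\HH$ are understood to act on factor $0$, so $\gamma_a=\gamma_a^0$. For $s\ge1$, let
\[
G_s=\frac12\sum_a\gamma_a^s\gamma_a.
\]
This skew-adjoint operator was used by Bravyi \cite{B05} to characterize Gaussian states. Conjugation by $e^{\theta G_s}$ maps $\gamma_a$ to $\cos\theta\,\gamma_a+\sin\theta\,\gamma_a^s$ and $\gamma_a^s$ to $\cos\theta\,\gamma_a^s-\sin\theta\,\gamma_a$, and it fixes the other copies. Hence, if $Y$ has degree at most $d$, then $e^{\theta G_s}Ye^{-\theta G_s}$ has degree at most $d$ and is a trigonometric polynomial of degree at most $d$ in $\theta$.

We recall Bernstein's inequalities. If $f$ is a trigonometric polynomial of degree at most $d$ with values in a normed space and $\|f\|\le1$ on $\R$, then $\|f'\|\le d$ on $\R$ and $\|f(i\lambda)\|\le e^{d|\lambda|}$ for real $\lambda$.

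The operators $\gamma_a^s\gamma_a$, $a\le n$, commute and square to $-1$. Therefore
\begin{equation}\label{eq:expG}
e^{\theta G_s}=\cos^n(\theta/2)\sum_S\tan^{|S|}(\theta/2)\,\gamma_S^s\gamma_S^*.
\end{equation}
Take the expectation of factor $s$ in a homogeneous unit vector $\phi$. Only even sets $S$ survive, and we obtain the following operator on factor $0$:
\[
M_\theta(\phi)=\cos^n(\theta/2)\sum_S\tan^{|S|}(\theta/2)\,\langle\gamma_S\rangle_\phi\,\gamma_S^*.
\]
It is even, and it is self-adjoint if $\theta$ is real or imaginary. For $p=\tan(\theta/2)>0$, we get
\begin{equation}\label{eq:F}
F_p(\phi):=(1+p^2)^{-n/2}Z_p(\phi)=\langle M_\theta(\phi)\rangle_\phi=\langle e^{\theta G_1}\rangle_{\phi\otimes\phi}\le1.
\end{equation}
In particular,
\begin{equation}\label{eq:Zbound}
Z_p(\phi)\le e^{p^2n/2}\qquad\text{and}\qquad W_{2j}(\phi)\le\Big(\frac{en}{2j}\Big)^j,
\end{equation}
where the second bound follows from the first with $p^2=2j/n$. Bounds of this type are known, see \cite{HO,ACKK}. We measure the loss in the first bound by the \emph{defect}
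\[
D_p(\phi)=\frac{p^2n}2-\log Z_p(\phi)\ \in\ \Big[0,\frac{p^2n}2\Big].
\]

\section{A general lower bound for the Gaussian rank}\label{sec:general}

We show that a short sum $\psi$ of Gaussian states has a defect much smaller than $p^2n$. For the application, we need this for the low-energy part of $\psi$, which we will extract with a polynomial $\sigma$ in $H$. The immediate bound on the Gaussian rank of $\sigma\psi$ is too large for this purpose, so we keep $\sigma$ in the argument.

\subsection{Operators of low degree}

Define linear maps $\partial_a$ by $\partial_a\gamma_S=\gamma_a\gamma_S$ if $a\in S$ and $\partial_a\gamma_S=0$ otherwise. For $R=\{r_1<\dots<r_k\}$, let $\partial_R=\partial_{r_1}\cdots\partial_{r_k}$. We have $\gamma_aY=2\partial_aY\pm Y\gamma_a$, with the plus sign for even $Y$ and the minus sign for odd $Y$. By induction, every even operator $\sigma$ satisfies
\begin{equation}\label{eq:leibniz}
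\gamma_A\sigma=\sum_{R\subset A}\sgn(R,A\setminus R)\,2^{|R|}\,(\partial_R\sigma)\,\gamma_{A\setminus R}.
\end{equation}

\begin{lem}\label{lem:deriv}
If $\sigma\in\cA_d$ and $\|\sigma\|\le1$, then $\sum_R\lambda^{2|R|}(\partial_R\sigma)^*(\partial_R\sigma)\le e^{2\lambda d}$ for all $\lambda>0$.
\end{lem}

\begin{proof}
Define $\mathcal N_\rho\gamma_S=\rho^{|S|}\gamma_S$. On two copies,
\[
f(\theta):=e^{\theta G_1}\sigma e^{-\theta G_1}=\sum_R\pm\sin^{|R|}\theta\;\gamma_R^1\;\mathcal N_{\cos\theta}(\partial_R\sigma),
\]
and $\|f(i\lambda)\|\le e^{\lambda d}$ by Bernstein's inequality. Put $Y_R=\mathcal N_{\cosh\lambda}(\partial_R\sigma)$. Taking the normalized partial trace of $f(i\lambda)^*f(i\lambda)$ over factor $1$ gives
\[
\sum_R(\sinh\lambda)^{2|R|}\,Y_R^*Y_R\le e^{2\lambda d}.
\]
For real $\theta$, the map $\mathcal N_{\cos\theta}$ is conjugation by $e^{\theta G_1}$ followed by this partial trace. So $\mathcal N=\mathcal N_{1/\cosh\lambda}$ is unital and completely positive, and the Kadison--Schwarz inequality yields $(\partial_R\sigma)^*(\partial_R\sigma)\le\mathcal N(Y_R^*Y_R)$. It remains to apply $\mathcal N$ to the last display and to use $\sinh\lambda\ge\lambda$.
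\end{proof}

\subsection{A doubling inequality}

In this subsection, $\psi$ is a homogeneous unit vector and $\sigma\in\cA_d$ is even, with $\|\sigma\|\le1$ and $\sigma\psi\ne0$. We put
\begin{equation}\label{eq:phiL}
\phi=\frac{\sigma\psi}{\|\sigma\psi\|},\qquad L=\log\frac{n\,\chi(\psi)}{\|\sigma\psi\|^4}\ \ge\ \log n.
\end{equation}
The trivial bound on the defect grows by a factor of four when $p$ is doubled. Proposition~\ref{prop:Schur} and Lemma~\ref{lem:dim} show that the defect of $\phi$ essentially grows by a factor of at most two.

\begin{prop}\label{prop:doubling}
For $0<p\le1/10$,
\[
D_{2p}(\phi)\le2D_p(\phi)+C\big(L+\sqrt p\,d+p^{8/3}n\big).
\]
\end{prop}

\begin{proof}
If $p^2n<1$, then $D_{2p}(\phi)<2$ and there is nothing to prove. Otherwise, let $m=\lceil2p^2n\rceil\le3p^2n$. Then
\begin{equation}\label{eq:binom}
\binom n{m-j}\le(6p^2)^j\binom nm,\qquad0\le j\le m.
\end{equation}
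Choose $q$ that maximizes $p^qW_q(\phi)$, and write $W=W_q(\phi)$. Then $p^qW\ge Z_p(\phi)/(n+1)$ and $p^qW\ge1$. Hence $2^q\le Z_{2p}(\phi)\le e^m$, so $q\le2m$.

\emph{Step 1: the test vectors.} Let $u_S=\langle\gamma_S\rangle_\phi$ for $|S|=q$. For $v\in\HH$ and $|T|\ge q$, put
\[
x_T(v)=\sum_{S\subset T,\ |S|=q}\sgn(T\setminus S,S)\,u_S\,\gamma_{T\setminus S}\,v.
\]
Each summand of $x_T(\phi)$ has inner product $|u_S|^2$ with $\gamma_T\phi$. Therefore
\begin{equation}\label{eq:diag}
\sum_{|T|=m+q}\langle x_T(\sigma\psi),\gamma_T\phi\rangle=\|\sigma\psi\|\binom{n-q}mW.
\end{equation}
By \eqref{eq:leibniz} and the identity $\sgn(R,B)\sgn(R\cup B,S)=\sgn(R,B\cup S)\sgn(B,S)$, we have, for $|T|=m+q$,
\[
x_T(\sigma\psi)=\sum_{k=0}^mx_T^{(k)},\qquad
x_T^{(k)}=2^k\sum_{R\subset T,\ |R|=k}\sgn(R,T\setminus R)\,(\partial_R\sigma)\,x_{T\setminus R}(\psi).
\]

\emph{Step 2: dimensions.} For fixed $k$, all the $x_T^{(k)}$ belong to $\sum_{|R|=k}(\partial_R\sigma)\cA_{m-k}\psi$. By Lemma~\ref{lem:dim} and \eqref{eq:binom}, the dimension of this space is at most
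\begin{equation}\label{eq:dimk}
\binom nk\chi(\psi)\,2^{1-m+k}\binom n{m-k}\le\chi(\psi)\,2^{1-m}\binom nm\Big(\frac{Cp^2n}k\Big)^k.
\end{equation}

\emph{Step 3: norms.} Expanding the squares gives
\[
\sum_{|T|=m+q-k}\|x_T(\psi)\|^2=\sum_{|A|=|A'|=m-k}\langle\gamma_A\psi,\gamma_{A'}\psi\rangle\sum_{\substack{T\supset A\cup A'\\|T|=m+q-k}}\pm\,\overline{u_{T\setminus A}}\,u_{T\setminus A'}.
\]
Let $A_1=A\setminus A'$ and $A_2=A'\setminus A$, both of cardinality $j$, and put $w(B)=(\sum_{S\supset B}|u_S|^2)^{1/2}$. The inner product has modulus $|\langle\gamma_{A_1\cup A_2}\rangle_\psi|$, and the inner sum has modulus at most $w(A_1)w(A_2)$. There are at most $\binom n{m-k-j}$ choices of $A\cap A'$, and $\sum_{|B|=j}w(B)^2=\binom qjW$. The Cauchy--Schwarz inequality in $(A_1,A_2)$, followed by \eqref{eq:Zbound}, \eqref{eq:binom} and $q\le6p^2n$, gives
\begin{align*}
\sum_{|T|=m+q-k}\|x_T(\psi)\|^2&\le W\sum_{j=0}^{m-k}\binom n{m-k-j}\binom qj\left[\binom{2j}jW_{2j}(\psi)\right]^{1/2}\\
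&\le W\binom nm(6p^2)^k\sum_{j=0}^{m}\Big(\frac{Cp^{8/3}n}j\Big)^{3j/2}
\le nW\binom nm(6p^2)^ke^{Cp^{8/3}n}.
\end{align*}
Each $x_T^{(k)}$ has at most $\binom{3m}k$ summands. Using Lemma~\ref{lem:deriv} with $\lambda=\sqrt p$, we obtain
\begin{align}
\sum_{|T|=m+q}\|x_T^{(k)}\|^2&\le\binom{3m}k\Big(\frac4p\Big)^ke^{2\sqrt p\,d}\sum_{|T|=m+q-k}\|x_T(\psi)\|^2\notag\\
&\le nW\binom nm\Big(\frac{Cp^3n}k\Big)^ke^{2\sqrt p\,d+Cp^{8/3}n}.\label{eq:normk}
\end{align}

\emph{Step 4: the trace--rank inequality.} For each $k$, we apply Proposition~\ref{prop:Schur} to $x_T^{(k)}$ and $y_T=\gamma_T\phi$, where $|T|=m+q$, and insert \eqref{eq:gram}, \eqref{eq:dimk} and \eqref{eq:normk}. The factors that depend on $k$ combine to $(Cp^{8/3}n/k)^{3k}\le e^{Cp^{8/3}n}$. Let $\Delta=L+\sqrt p\,d+p^{8/3}n$. Summing over $k$ and comparing with \eqref{eq:diag}, we find
\[
\binom{n-q}m^4W^4\le e^{C\Delta}\,2^{-m}\binom nm^3W^2\,p^{-2m-2q}\,e^{p^2n}Z_{2p}(\phi).
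\]
Here $\chi(\psi)$, $\|\sigma\psi\|^{-4}$ and the powers of $n$ have been absorbed into $e^{C\Delta}$. By Stirling's formula and the choice of $m$,
\[
(2p^2)^m\binom{n-q}m^4\binom nm^{-3}\ge\frac{(2p^2n)^m}{m!}\Big(1-\frac{3m}n\Big)^{4m}\ge\frac cn\,e^{2p^2n-Cp^4n}.
\]
Since $p^qW\ge Z_p(\phi)/(n+1)$, it follows that $Z_{2p}(\phi)\ge e^{p^2n-C\Delta}Z_p(\phi)^2$. This is the assertion.
\end{proof}

\begin{thm}\label{thm:defect}
With the notation \eqref{eq:phiL}, for $0<p\le1/10$,
\[
D_p(\phi)\le C\big(p^{9/4}n+p^{1/4}d+p^{-1/4}L\big).
\]
\end{thm}

\begin{proof}
Choose an integer $j$ with $p^{-1/4}\le2^j<2p^{-1/4}$. Proposition~\ref{prop:doubling}, applied with $p/2,\dots,p/2^j$, gives
\[
D_p(\phi)\le2^jD_{p/2^j}(\phi)+C\,2^j\big(L+\sqrt p\,d+p^{8/3}n\big).
\]
The first term is at most $2^{-j}p^2n\le p^{9/4}n$, and $8/3-1/4>9/4$.
\end{proof}

\section{Lower bounds for the SYK model}\label{sec:syk}

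\subsection{Regular Hamiltonians}

We use only two properties of the random coefficients.

\begin{prop}\label{prop:regular}
There is an absolute constant $K\ge1$ such that, with probability at least $1-C2^{-n}$,
\begin{itemize}
\item[\rm(R1)] the matrix $(J_{ab\mu\nu})$ with rows $(a,b)$ and columns $(\mu,\nu)$ has operator norm at most $K/\sqrt n$,
\item[\rm(R2)] $\|(\ad_H^k\gamma_a)_a\|_\col\le K^kk!\,\sqrt n$ for all $k\ge1$.
\end{itemize}
\end{prop}

To prove (R2), we dominate operator moments by scalar moments, in the spirit of \cite{HT}.

\begin{proof}
Let $\Gamma$ be an $n\times n\times n\times n$ array of independent standard real Gaussian variables. We may assume that $J=(24n^3)^{-1/2}\sum_\pi\sgn(\pi)\Gamma^\pi$, where $\Gamma^\pi$ runs through the $24$ arrays obtained by permuting the four indices. Each $\Gamma^\pi$ is a standard Gaussian $n^2\times n^2$ matrix, so its norm exceeds $3n$ with probability at most $e^{-n^2/2}$. This gives (R1).

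Let $\|\Gamma\|$ be the norm of $\Gamma$ as a $4$-linear form on Euclidean $\R^n$. By a net argument and Gaussian concentration, $(\E\|\Gamma\|^l)^{1/l}\le C\sqrt n$ for $1\le l\le4n$. We have
\begin{equation}\label{eq:commH}
[H,\gamma_a]=-\frac13\sum_{b,\mu,\nu}J_{ab\mu\nu}\gamma_b\gamma_\mu\gamma_\nu.
\end{equation}
We iterate this formula with the Leibniz rule, without simplifying any products. As $1\cdot3\cdots(2k-1)\le2^kk!$, the family $(\ad_H^k\gamma_a)_a$ becomes a linear combination of at most $48^kk!$ families $(\tau_a)_a$, with coefficients of modulus at most $n^{-3k/2}$.

Each such family is described by a rooted ternary tree with $k$ inner vertices and $2k+1$ leaves. The root edge carries the index $a$, and the indices of all other edges are summed over. Every inner vertex contributes an entry of some $\Gamma^\pi$, and the leaves contribute a product of Majorana operators.

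Let $\hat\tau_a\in\R$ arise from $\tau_a$ by replacing all Majorana operators by $1$. Induction over the tree gives $\|\hat\tau\|_2\le\|\Gamma\|^kn^{k+1/2}$. Every monomial in the entries of $\Gamma$ has non-negative expectation, and every product of Majorana operators has trace of modulus at most $2^{n/2}$. Hence, for every integer $l\ge1$,
\[
\E\|(\tau_a)\|_\col^{2l}\le\E\tr\Big(\sum_a\tau_a^*\tau_a\Big)^l\le2^{n/2}\,\E\|\hat\tau\|_2^{2l}\le2^{n/2}n^{(2k+1)l}\,\E\|\Gamma\|^{2kl}.
\]
For $k\le n$, take $l=\lceil n/k\rceil$, so that $n\le kl\le2n$. By Minkowski's inequality, the $L_{2l}$-norm of $\|(\ad_H^k\gamma_a)\|_\col$ is at most $C_1^kk!\sqrt n$ for an absolute constant $C_1\ge1$. By Markov's inequality, (R2) holds with the constant $2C_1$ for all $k\le n$, outside an event of probability $n4^{-n}$.

Finally, $8H=\sum_a\gamma_a[\gamma_a,H]$. So the case $k=1$ and \eqref{eq:CS} give $\|H\|\le C_1n$. For $k>n$, we then have $\|\ad_H^k\gamma_a\|\le(2C_1n)^k\le(2eC_1)^kk!$, which completes the proof of (R2).
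\end{proof}

For the rest of the paper, $H$ is a fixed operator of the form \eqref{eq:H} that satisfies (R1) and (R2). Then $-H$ satisfies them too, and $\|H\|\le Kn$ as above. Put $\gamma_a(z)=e^{zH}\gamma_ae^{-zH}$ and $z_0=1/(2K)$. Summing the Taylor series for real $z$ and then conjugating with a unitary, we get
\begin{equation}\label{eq:analytic}
\|(\gamma_a(z))_a\|_\col\le2\sqrt n\qquad\text{for }|{\rm Re}\,z|\le z_0.
\end{equation}

\subsection{Three estimates on several copies}

We work on $\HH^{\otimes(t+1)}$ and put $X_s=[H,G_s]$ for $1\le s\le t$. These operators are self-adjoint and have degree at most four. By Bernstein's inequality, $\|X_s\|\le4Kn$. Differentiating $e^{\theta G_s}He^{-\theta G_s}$ twice at $\theta=0$ gives
\begin{equation}\label{eq:double}
[G_s,X_s]=4H-\Xi_s,\qquad\Xi_s=\frac12\sum_{a,b,\mu,\nu}J_{ab\mu\nu}\gamma_a\gamma_b\gamma_\mu^s\gamma_\nu^s.
\end{equation}
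We will see that $\sum_sX_s$ is close to zero near a product state, whereas a small rotation shifts it by a multiple of the energy. The next three lemmas control the terms that occur.

\begin{lem}\label{lem:small}
Let $\mathcal V\subset\HH$ be a $\Pi$-invariant subspace with $\dim\mathcal V\le e^{yn}$, where $0<y\le1/e$. Let $1\le s\le t$, and let $\Phi$ be a unit vector in $\mathcal M_s=\HH^{\otimes s}\otimes\mathcal V\otimes\HH^{\otimes(t-s)}$. Then, with $\alpha=4Kn\sqrt y\log(1/y)$,
\[
|\langle X_s\rangle_\Phi|\le\alpha\qquad\text{and}\qquad|\langle[G_{s'},X_s]\rangle_\Phi|\le4\alpha\quad\text{for }s'\ne s.
\]
\end{lem}

\begin{proof}
Let $v$ be a homogeneous unit vector and $\lambda\in\R$. The operator $M_{i\lambda}(v)$ is even and self-adjoint, so its norm equals $|\langle M_{i\lambda}(v)\rangle_{v'}|$ for some homogeneous unit vector $v'$. The Cauchy--Schwarz inequality and \eqref{eq:Zbound} give
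\[
\|M_{i\lambda}(v)\|\le\cosh^n(\lambda/2)\,e^{\lambda^2n/8}\le e^{\lambda^2n/4}.
\]
Choose an orthonormal basis $(v_j)$ of $\mathcal V$ that consists of homogeneous vectors. Write $\Phi=\sum_j\Phi_j$, where factor $s$ of $\Phi_j$ equals $v_j$. Then
\[
\|e^{i\lambda G_s/2}\Phi\|^2\le e^{\lambda^2n/4}\Big(\sum_j\|\Phi_j\|\Big)^2\le e^{\lambda^2n/4+yn}.
\]
As $iG_s$ is self-adjoint, Jensen's inequality with $\lambda=\pm2\sqrt y$ yields $|\langle G_s\rangle_\Phi|\le\sqrt y\,n$.

Now consider the entire function
\[
\zeta(z)=\langle e^{zH}G_se^{-zH}\rangle_\Phi=\frac12\sum_a\langle\gamma_a^s\gamma_a(z)\rangle_\Phi.
\]
By \eqref{eq:CS} and \eqref{eq:analytic}, $|\zeta(z)|\le n$ for $|{\rm Re}\,z|\le z_0$. For imaginary $z$, the operator $e^{-zH}$ is unitary and preserves $\mathcal M_s$, so $|\zeta(z)|\le\sqrt y\,n$. The three lines theorem gives $|\zeta(z)|\le\sqrt{ey}\,n$ for $|z|\le z_0/\log(1/y)$. By Cauchy's estimate, $|\langle X_s\rangle_\Phi|=|\zeta'(0)|\le\alpha$.

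For $s'\ne s$, the operator $G_{s'}$ acts on factor $s$ by $I$ or $\Pi$, so it preserves $\mathcal M_s$. Thus $\theta\mapsto\langle e^{\theta G_{s'}}X_se^{-\theta G_{s'}}\rangle_\Phi$ is a trigonometric polynomial of degree at most four that is bounded by $\alpha$. Bernstein's inequality gives the second claim.
\end{proof}

The next lemma is the only place where (R1) is used. Its proof splits off one Majorana operator and squares the remaining cubic terms, as in the sum-of-squares certificates of \cite{HO}.

\begin{lem}\label{lem:xi}
If $t\le n$, then $\|\sum_{s=1}^t\Xi_s\|\le4K\sqrt t\,n$.
\end{lem}

\begin{proof}
Put $h_{ab}^s=\sum_{\mu,\nu}J_{ab\mu\nu}\gamma_\mu^s\gamma_\nu^s$ and $Y_a^s=\sum_b\gamma_bh_{ab}^s$. Let $h_{ab}$ and $Y_a$ be their sums over $1\le s\le t$. Then $\sum_s\Xi_s=\frac12\sum_a\gamma_aY_a$. From \eqref{eq:commH}, we get
\[
[G_s,[G_s,[H,\gamma_a]]]=-3[H,\gamma_a]-2Y_a^s.
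\]
By (R2) and Bernstein's inequality for the norm $\|\cdot\|_\col$, the family on the left has norm at most $9K\sqrt n$. So $\|(Y_a^s)_a\|_\col\le6K\sqrt n$.

The $h_{ab}^s$ are skew-adjoint, and they commute with all Majorana operators of the other copies. For $s\ne s'$, this implies
\[
(Y_a^s)^*Y_a^{s'}+(Y_a^{s'})^*Y_a^s=\sum_b\big((h_{ab}^s)^*h_{ab}^{s'}+(h_{ab}^{s'})^*h_{ab}^s\big).
\]
With $Q_{\mu\nu}=\sum_{s=1}^t\gamma_\mu^s\gamma_\nu^s$ and (R1), we conclude that
\[
\sum_aY_a^*Y_a\le36K^2tn+\sum_{a,b}h_{ab}^*h_{ab}\le36K^2tn+\frac{K^2}n\sum_{\mu\ne\nu}Q_{\mu\nu}^*Q_{\mu\nu}.
\]
For $s\ne s'$, the operator $\sum_\mu\gamma_\mu^s\gamma_\mu^{s'}$ is skew-adjoint, and hence
\[
\sum_{\mu\ne\nu}(\gamma_\mu^s\gamma_\nu^s)^*\gamma_\mu^{s'}\gamma_\nu^{s'}=n+\Big(\sum_\mu\gamma_\mu^s\gamma_\mu^{s'}\Big)^2\le n.
\]
It follows that $\sum_{\mu\ne\nu}Q_{\mu\nu}^*Q_{\mu\nu}\le tn^2+t^2n\le2tn^2$. So $\|(Y_a)\|_\col^2\le38K^2tn$, and \eqref{eq:CS} finishes the proof.
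\end{proof}

Finally, operators of low degree cannot remove much energy. The argument by conjugation with $e^{zH}$ is standard for local Hamiltonians, see \cite{AKL}.

\begin{lem}\label{lem:keep}
Let $0<\varepsilon,x\le1$ with $x\log(4e^2/x^2)\le\varepsilon/(4K)$. Let $\phi$ be a unit vector in the range of $\one_{\{H\ge\varepsilon n\}}$ and $\Psi=\phi^{\otimes(t+1)}$. If $\sigma$ has degree at most $xn$ in the operators $\gamma_a^s$, $0\le s\le t$, then
\[
\langle\sigma\Psi,H\sigma\Psi\rangle\ge\frac{\varepsilon n}2\|\sigma\Psi\|^2-2Kn\,e^{-\varepsilon n/(4K)}\|\sigma\|^2.
\]
\end{lem}

\begin{proof}
Let $P=\one_{\{H<\varepsilon n/2\}}$. The $\gamma_a(-z_0)$ anticommute, so $l$ applications of \eqref{eq:analytic} give
\[
\sum_{|S|=l}\|P\gamma_S\phi\|^2\le\frac{e^{z_0\varepsilon n}}{l!}\sum_{a_1,\dots,a_l}\|\gamma_{a_1}(-z_0)\cdots\gamma_{a_l}(-z_0)\,e^{-z_0H}\phi\|^2\le\frac{(4n)^l}{l!}\,e^{-z_0\varepsilon n}.
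\]
Write $\sigma=\sum_{|S|\le xn}\sigma_S\gamma_S$, where the $\sigma_S$ are polynomials in the $\gamma_a^s$ with $s\ge1$. They commute with $H$. Moreover, $\|\sigma_S\|\le\|\sigma\|$, because $\sigma_S$ is the average of $\sigma\gamma_S^*$ over the $*$-automorphisms that change the signs of some of the $\gamma_a^0$. Therefore
\[
\|P\sigma\Psi\|^2\le\|\sigma\|^2\binom n{\le xn}\sum_{l\le xn}\frac{(4n)^l}{l!}\,e^{-z_0\varepsilon n}\le\|\sigma\|^2\Big(\frac{4e^2}{x^2}\Big)^{xn}e^{-z_0\varepsilon n}\le\|\sigma\|^2e^{-\varepsilon n/(4K)}.
\]
The claim follows from $H\ge\varepsilon n/2-2KnP$.
\end{proof}

\subsection{States of extensive energy}

The next result is the counterpart of Theorem~\ref{thm:defect}. What matters is that $17/8<9/4$.

\begin{thm}\label{thm:overlap}
There are absolute constants $c,C>0$ such that, for $0<\varepsilon\le1$ and $0<p\le c\,\varepsilon^{40}$, every homogeneous unit vector $\phi$ in the range of $\one_{\{H\ge\varepsilon n\}}$ satisfies
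\[
F_p(\phi)\le C\exp\big(-c\,\varepsilon^3p^{17/8}n\big).
\]
\end{thm}

\begin{proof}
Let $t$ be the smallest even integer with $t\ge(8K/\varepsilon)^2$, and put
\[
\theta=2\arctan p\in[p,2p],\qquad x=p^{17/8},\qquad y=x\log(e/x),\qquad k=\lfloor xn/4\rfloor.
\]
Since $F_p\le1$, we may assume that $\varepsilon^3xn\ge8$. Then $k\ge xn/8\ge1$. If $c$ is small enough, then $t\le n$ and the conditions on $x$ and $y$ in Lemmas~\ref{lem:small} and~\ref{lem:keep} hold.

Let $\Psi=\phi^{\otimes(t+1)}$ and $U=e^{\theta G_1}\cdots e^{\theta G_t}$. If we expand every factor of $U$ by \eqref{eq:expG}, only even sets contribute to the expectation in $\Psi$. By Jensen's inequality,
\begin{equation}\label{eq:lower}
\langle U\rangle_\Psi=\langle M_\theta(\phi)^t\rangle_\phi\ge F_p(\phi)^t.
\end{equation}
We bound the left-hand side from above by means of $X=\sum_{s=1}^tX_s$ and $X'=UXU^*$. Both have degree at most four and norm at most $4tKn$.

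\emph{Step 1: quadratic forms.} As a function of $\theta$, the operator $X'$ is a trigonometric polynomial of degree at most $4t$. Taylor's formula, Bernstein's inequality and \eqref{eq:double} give
\[
X'=X+4\theta tH-\theta\sum_s\Xi_s+\theta\sum_{s\ne s'}[G_{s'},X_s]+E,\qquad\|E\|\le32K\theta^2t^3n.
\]
Let $\mathcal K$ be the space of all vectors $\sigma\Psi$, where $\sigma$ has degree at most $xn$. The space $\mathcal V=\cA_{xn}\phi$ is $\Pi$-invariant and has dimension at most $e^{yn}$. Also, $\mathcal K\subset\mathcal M_s$ for all $s$. So Lemma~\ref{lem:small} applies on $\mathcal K$, with $\alpha\le Cp^{33/32}n$.

Put $\beta=\theta t\varepsilon n$. By the choice of $t$, we have $4K\theta\sqrt t\,n\le\beta/2$. The remaining errors satisfy
\[
\frac{t\alpha+4\theta t^2\alpha+32K\theta^2t^3n}\beta\le C\Big(\frac{p^{1/32}}\varepsilon+\frac p{\varepsilon^5}\Big)\le\frac18
\]
if $c$ is small enough. By Lemmas~\ref{lem:small} and~\ref{lem:xi}, all $\Phi\in\mathcal K$ therefore satisfy
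\begin{equation}\label{eq:forms}
|\langle\Phi,X\Phi\rangle|\le\frac\beta8\|\Phi\|^2,\qquad|\langle\Phi,(X'-4\theta tH)\Phi\rangle|\le\beta\|\Phi\|^2.
\end{equation}
Let $A=I-X'/(8K\theta tn)$, $\eta=\varepsilon/(8K)$ and $\delta=e^{-\varepsilon n/(4K)}$. Then $\|A\|\le1/p$. Combining \eqref{eq:forms} with $\|H\|\le Kn$ and Lemma~\ref{lem:keep}, we obtain
\begin{equation}\label{eq:A}
0\le\langle\sigma\Psi,A\sigma\Psi\rangle\le(1-\eta)\|\sigma\Psi\|^2+\delta\|\sigma\|^2
\end{equation}
for all $\sigma$ of degree at most $xn$.

\emph{Step 2: tail bounds.} The vectors $X^j\Psi$, $j\le k$, belong to $\mathcal K$. By \eqref{eq:forms}, the compression of $X$ to $\mathcal K$ has norm at most $\beta/8$. Hence $\|X^k\Psi\|\le(\beta/8)^k$, and
\begin{equation}\label{eq:tail1}
\|\one_{\{X>\beta/4\}}\Psi\|\le2^{-k}.
\end{equation}
The vectors $\Phi_j=A^j\Psi$, $j\le k$, also belong to $\mathcal K$, where the form of $A$ is non-negative. So \eqref{eq:A} gives, for $j<k$,
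\[
\|\Phi_{j+1}\|^2=\langle\Phi_{j+1},A\Phi_j\rangle\le\frac{\langle A\rangle_{\Phi_j}+\langle A\rangle_{\Phi_{j+1}}}2\le\frac{1-\eta}2\big(\|\Phi_j\|^2+\|\Phi_{j+1}\|^2\big)+\delta p^{-2k}.
\]
It follows that $\|\Phi_{j+1}\|^2\le(1-\eta)\|\Phi_j\|^2+2\delta p^{-2k}$. For small $c$, we have $\delta\le p^{4k}$ and $p\le\eta/2$, and thus
\[
\|\Phi_k\|^2\le(1-\eta)^k+2\delta p^{-2k}/\eta\le2(1-\eta)^k.
\]
On the range of $Q=\one_{\{X'\le\beta/4\}}$, we have $A\ge1-\eta/4$. Therefore
\begin{equation}\label{eq:tail2}
\|Q\Psi\|^2\le2(1-\eta)^k(1-\eta/4)^{-2k}\le2e^{-\eta k/2}.
\end{equation}

\emph{Step 3: conclusion.} Since $(I-Q)U=U\one_{\{X>\beta/4\}}$, the bounds \eqref{eq:tail1} and \eqref{eq:tail2} give
\[
|\langle U\rangle_\Psi|\le\|Q\Psi\|+\|(I-Q)U\Psi\|\le3e^{-\eta k/4}.
\]
By \eqref{eq:lower}, $F_p(\phi)\le3e^{-\eta k/(4t)}$. It remains to note that $\eta k/t\ge c\,\varepsilon^3xn$.
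\end{proof}

\subsection{Proof of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We work on the event of Proposition~\ref{prop:regular}. Let $0<\varepsilon\le1/2$ and $p=c_0\varepsilon^{40}$, where $c_0$ is a small absolute constant. The constants $c$ and $C$ in the following argument do not depend on $c_0$. We claim that every homogeneous unit vector $\psi$ satisfies
\begin{equation}\label{eq:claim}
\|\one_{\{H\ge2\varepsilon n\}}\psi\|^4\le16n\,\chi(\psi)\,e^{-p^{5/2}n}.
\end{equation}
Suppose that this fails. Then, in particular, $p^{5/2}n\ge1$.

Let $\kappa=\lceil8K^2\varepsilon^{-2}p^2n\rceil$. For $|E|\le Kn$, let $f(E)$ be the probability of at least $\kappa(\frac12+\frac{3\varepsilon}{4K})$ successes in $\kappa$ independent trials with success probability $\frac12+\frac E{2Kn}$. This is a polynomial of degree at most $\kappa$ with values in $[0,1]$. By Hoeffding's inequality, $f(E)\le e^{-p^2n}$ for $E\le\varepsilon n$, and $f(E)\ge1-e^{-p^2n}\ge1/2$ for $E\ge2\varepsilon n$.

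The operator $\sigma=f(H)$ is even, has norm at most one, and has degree at most $d=4\kappa\le C\varepsilon^{-2}p^2n$. Define $\phi$ and $L$ by \eqref{eq:phiL}. Since $\|\sigma\psi\|\ge\frac12\|\one_{\{H\ge2\varepsilon n\}}\psi\|$, the failure of \eqref{eq:claim} implies $L\le p^{5/2}n$. By Theorem~\ref{thm:defect},
\begin{equation}\label{eq:final1}
F_p(\phi)\ge e^{-D_p(\phi)}\ge\exp\big(-C\varepsilon^{-2}p^{9/4}n\big).
\end{equation}

On the other hand, $\|\one_{\{H<\varepsilon n\}}\phi\|\le e^{-p^2n+L/4}\le e^{-p^2n/2}$. Let $\phi'$ be the normalization of $\one_{\{H\ge\varepsilon n\}}\phi$. It is homogeneous, and $\|\phi-\phi'\|\le2e^{-p^2n/2}$. By the last formula in \eqref{eq:F} and Theorem~\ref{thm:overlap},
\begin{equation}\label{eq:final2}
F_p(\phi)\le F_p(\phi')+4\|\phi-\phi'\|\le C\exp\big(-c\,\varepsilon^3p^{17/8}n\big).
\end{equation}
As $p^{9/4}n\ge1$, the bounds \eqref{eq:final1} and \eqref{eq:final2} imply $\varepsilon^5\le Cp^{1/8}=Cc_0^{1/8}\varepsilon^5$. This is false for small $c_0$, which proves \eqref{eq:claim}.

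Gaussian states are homogeneous, so the two homogeneous components of an arbitrary unit vector $\psi$ have Gaussian rank at most $\chi(\psi)$. We apply \eqref{eq:claim} to both components, with $H$ and with $-H$, and replace $2\varepsilon$ by $\varepsilon$. The theorem follows from the triangle inequality.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Define $\varepsilon$ by $c\,\varepsilon^{100}n=3\log(n\chi(\psi))$, with $c$ from Theorem~\ref{thm:main}. If $\varepsilon>1$, then \eqref{eq:energy} follows from $\|H\|\le Cn$. Otherwise, $\|\one_{\{|H|\ge\varepsilon n\}}\psi\|^2\le C/n$, and so $|\langle\psi,H\psi\rangle|\le\varepsilon n+C$, which again gives \eqref{eq:energy}.

For the second statement, note that $1-e_r(h)^2$ is the supremum of $|\langle h,\psi\rangle|^2$ over all unit vectors with $\chi(\psi)\le r$, and that $|\langle h,\psi\rangle|\le\|\one_{\{|H|\ge\varepsilon n\}}\psi\|$.
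\end{proof}

\begin{openprob}
Our bounds have the optimal dependence on $n$ for fixed $\varepsilon$, but we do not determine the dependence on $\varepsilon$. Can $\varepsilon^{100}$ in Theorem~\ref{thm:main} be replaced by $\varepsilon^2$?
\end{openprob}

\begin{openprob}
Theorem~\ref{thm:defect} does not depend on the Hamiltonian, whereas the proof of Lemma~\ref{lem:xi} is specific to quartic interactions. Does Theorem~\ref{thm:main}, possibly with another exponent, hold for the SYK models of every fixed even degree larger than four?
\end{openprob}

\end{document}
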